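\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[top=2.2cm,bottom=2.2cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\sprod}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\tr}{tr}
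\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Leb}{Leb}

\title{A short proof of half-delocalization for semiclassical measures of higher-dimensional quantum cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ferrari-Dominguez recently showed that the semiclassical measures of a quantum cat map carry at least half of the maximal Kolmogorov-Sinai entropy, provided that the map splits over the rationals into blocks with a single positive Lyapunov exponent. We give a short and self-contained proof, which needs no splitting and applies to every symplectic integer matrix. It rests on the von Neumann entropy of a randomly translated eigenvector, a quantity that is exactly subadditive at all times.
\end{abstract}

\section{Introduction}

How strongly can the eigenvectors of a quantized chaotic system concentrate in phase space? The question is usually asked of their semiclassical measures, the invariant measures of the classical system that describe where the eigenvectors lie in the semiclassical limit. For the Laplacian on a compact negatively curved manifold, Rudnick and Sarnak \cite{RS} conjectured that only the Liouville measure can occur. Anantharaman \cite{A08} showed that the measures which do occur have positive Kolmogorov-Sinai entropy. With Nonnenmacher, she conjectured that this entropy is at least half of the upper bound in Ruelle's inequality, and proved it in constant curvature \cite{AN1,AN2}. Surfaces of variable curvature were then treated by Rivi\`ere \cite{R10}. A recent survey is \cite{N26}.

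We consider the same problem for the quantum cat maps of Hannay and Berry \cite{HB}, which quantize the action of a matrix $A\in\Sp_{2d}(\Z)$ on the torus $\T^{2d}$. The Lyapunov exponents of $A$ are the numbers $\lambda=\log|\alpha|$, where $\alpha$ runs over its eigenvalues with multiplicity. Writing $\lambda_{max}$ for the largest one, we set
\begin{equation*}
\Lambda_+(A)=\sum_{\lambda>0}\lambda
\qquad\text{and}\qquad
\Lambda_0(A)=\sum_{\lambda>0}\max\Big(\lambda-\frac{\lambda_{max}}{2},0\Big)\le\frac{\Lambda_+(A)}{2}.
\end{equation*}
The first quantity is the entropy of the Lebesgue measure, and the conjecture predicts that
\begin{equation}\label{eq_half}
h_{KS}(\mu,A)\ge\frac{\Lambda_+(A)}{2}
\end{equation}
for every semiclassical measure $\mu$. For $d=1$ this follows from a theorem of Brooks \cite{B10}. In any dimension, Rivi\`ere \cite{R11} obtained the lower bound $\Lambda_0(A)$, which matches \eqref{eq_half} only when the positive exponents are all equal. The loss comes from the Ehrenfest time: the quantum entropies used in this approach are approximately subadditive only while the evolved observables almost commute, and the fastest direction decides how long that lasts.

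Ferrari-Dominguez \cite[Thm.~1.1]{FD} recently proved \eqref{eq_half} when $\Q^{2d}$ is a symplectically orthogonal sum of invariant subspaces, on each of which $A$ has a single positive exponent. The proof gives each block its own Ehrenfest time. It combines conditional entropies of approximate quantum partitions, commutator bounds, an entropic uncertainty principle, and a dispersive estimate derived from the Cotlar-Stein lemma and from the theorem of \cite{A11} on products of Fourier integral operators. We show that a different choice of quantum entropy makes all these tools unnecessary, and the splitting as well.

\subsection{Main results}

Our first statement is \cite[Thm.~1.1]{FD} with its hypothesis on $A$ removed.

\begin{theorem}\label{thm_main}
For every $A\in\Sp_{2d}(\Z)$ and every semiclassical measure $\mu$ of $A$,
\begin{equation*}
h_{KS}(\mu,A)\ge\frac{\Lambda_+(A)}{2}=\frac{h_{KS}(\Leb,A)}{2}.
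\end{equation*}
\end{theorem}

We know of no earlier proof for general $A$.

\begin{remark}
The factor $1/2$ cannot be improved. Equality holds for the scarred measures $(\Leb+\delta_0)/2$ of Faure, Nonnenmacher and De Bi\`evre \cite{FNDB}, and for the measures on Lagrangian subtori found by Kelmer \cite{K10} when $A=\tilde A\oplus\tilde A^{-T}$ with $\tilde A\in\GL_d(\Z)$.
\end{remark}

At no extra cost, we prove the bound on every symplectic factor of the torus.

\begin{theorem}\label{thm_factor}
Let $A\in\Sp_{2d}(\Z)$, let $V$ be a rational symplectic $A$-invariant subspace and let $\mu$ be a semiclassical measure of $A$. The image $\mu_V$ of $\mu$ in $\T^{2d}/V^\sigma$ satisfies
\begin{equation*}
h_{KS}(\mu_V,A)\ge\frac{\Lambda_+(A_{|V})}{2}.
\end{equation*}
\end{theorem}

Since $\Lambda_0\le\Lambda_+/2$, this contains \cite[Thm.~1.3]{FD}. It also implies the general bound for split matrices \cite[Thm.~1.2]{FD}, which reads as follows.

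\begin{corollary}\label{cor_split}
Let $A\in\Sp_{2d}(\Z)$. Assume that $\R^{2d}$ is the $\sigma$-orthogonal direct sum of rational $A$-invariant subspaces $V_1,\dots,V_r$, on which the largest exponents of $A$ are $0<\lambda_1<\dots<\lambda_r$. For $i\le j$, put $\hat V_j=V_1\oplus\dots\oplus V_j$,
\begin{equation*}
w_{i,j}=\min\Big(\frac{\lambda_j}{\lambda_i}-1,1\Big)
\qquad\text{and}\qquad
B_j=\Lambda_0(A_{|\hat V_j})+\sum_{i<j}(w_{i,j}-w_{i+1,j})B_i.
\end{equation*}
Then $h_{KS}(\mu_{\hat V_j},A)\ge B_j$ for every $j$ and every semiclassical measure $\mu$ of $A$.
\end{corollary}

Here is an outline of the proof when the characteristic polynomial of $A$ is irreducible and $\Lambda_+(A)>0$. The quantum space has dimension $N^d$, and $(\Z/N\Z)^{2d}$ acts on it, up to phases, by quantum translations. Fix a large $m$ and a suitable set $K\subset\Z^{2d}$ of about $e^{m\Lambda_+(A)}$ points. Translate an eigenvector by
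\begin{equation}\label{eq_walk}
k_0+A^mk_1+\dots+A^{m(n-1)}k_{n-1},
\end{equation}
with $k_0,\dots,k_{n-1}$ independent and uniform in $K$, and let $S_n$ be the von Neumann entropy of the resulting mixed state.
\begin{itemize}
\item The phases cancel when translations act on mixed states, so these actions commute exactly. By convexity, this gives $S_n\le nS_1$ for every $n$.
\item The sums \eqref{eq_walk} stay distinct modulo $N$ until $mn\approx 2d\log N/\Lambda_+(A)$. They are then so numerous that $S_n$ is close to its largest possible value $d\log N$.
\item The entropy $S_1$ involves only finitely many translations. Its limit as $N\to\infty$ is therefore determined by $\mu$, and it is at most about $m\,h_{KS}(\mu,A)$.
\end{itemize}
Together, these three facts give \eqref{eq_half}. For a reducible polynomial there may be several time scales, which we combine by a summation by parts.

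\subsection{A panorama of the ideas used}

\subsubsection{Entropy production under noise}

The entropy $S_n$ is that of a Gram matrix, as in the dynamical entropy of Alicki and Fannes \cite{AF}. Alicki, Andries, Fannes and Tuyls \cite{AAFT} recovered the Kolmogorov-Sinai entropy from such matrices and applied this to toral automorphisms. Proposition \ref{prop_limit} is a variant of one half of their comparison. Alicki, {\L}ozi\'nski, Pako\'nski and \.Zyczkowski \cite{ALPZ} related these entropies to the decoherence of pure states of quantum maps, and described the expected linear growth followed by saturation.

Cat maps subject to random translations were studied by Fannjiang and Wo{\l}owski \cite{FW}, and in the quantum case by Fannjiang, Nonnenmacher and Wo{\l}owski \cite{FNW}. Their relaxation times are governed by a dimensionally averaged entropy, which is the height used in Section \ref{sec_time}. Our contribution is to apply this kind of noise to an eigenvector, and to turn saturation into a lower bound for the entropy of its semiclassical measure.

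\subsubsection{Entropy inequalities and random walks}

The convolution of a state with a measure on phase space goes back to Werner \cite{W84}, and entropy inequalities for it appear in \cite{HKV}. The first part of Lemma \ref{lem_subadd} is an instance of the standard monotonicity of Holevo information. It is a quantum counterpart of an inequality of Kaimanovich and Vershik \cite{KV}. See \cite{G26} for recent submodularity results on convolutions of several quantum states.

Walks of the type \eqref{eq_walk} modulo $N$ are studied for instance in \cite{DM,EV}. We need much less than their mixing, and Liouville's classical norm argument suffices. Finally, the plan of treating invariant symplectic blocks in succession, each on its own time scale and conditionally on the previous ones, is taken from \cite{FD}. We use other blocks, and we go from the fastest to the slowest rather than the reverse.

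\paragraph{Structure of the paper.} Section \ref{sec_entropy} proves the two standard properties of relative entropy that we need. Section \ref{sec_translations} introduces random translations and establishes subadditivity. The set $K$ is built in Section \ref{sec_time}, and the limit of $S_1$ is estimated in Section \ref{sec_limit}. The results stated above are proved in Section \ref{sec_proofs}.

\paragraph{Conventions and notations.} We write $\sigma$ for the standard symplectic form on $\R^{2d}$ and $|\cdot|$ for the Euclidean norm, so that $|\sigma(z,z')|\le|z||z'|$. A subspace $V\subset\R^{2d}$ is rational if it is spanned by integer vectors, and $V^\sigma$ is its $\sigma$-orthogonal. The characters of $\T^{2d}=\R^{2d}/\Z^{2d}$ are $e_k(x)=e^{2\pi i\sigma(k,x)}$, $k\in\Z^{2d}$. Hilbert spaces are finite-dimensional, with scalar products linear in the first variable. We put $\eta(x)=-x\log x$ and $\log^+x=\max(\log x,0)$.

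\section{Classical, quantum and relative entropies}\label{sec_entropy}

Let $A$ be an automorphism of a torus preserving a probability measure $\mu$. For a finite Borel partition $\CP$, put $H(\mu,\CP)=\sum_{P\in\CP}\eta(\mu(P))$ and $\CP_m=\CP\vee A\CP\vee\dots\vee A^m\CP$. The Kolmogorov-Sinai entropy is
\begin{equation}\label{eq_KS}
h_{KS}(\mu,A)=\sup_{\CP}\lim_{m\to\infty}\frac1m H(\mu,\CP_m).
\end{equation}

A \emph{state} is a positive semidefinite operator of trace one. The von Neumann entropy and the relative entropy of states are
\begin{equation*}
S(\rho)=\tr\eta(\rho)
\qquad\text{and}\qquad
D(\rho\Vert\tau)=\tr\rho(\log\rho-\log\tau),
\end{equation*}
with $D(\rho\Vert\tau)=+\infty$ unless $\ker\tau\subset\ker\rho$. If $\bar\rho=\sum_ip_i\rho_i$ is a convex combination of states with $p_i>0$, expanding the definitions gives
\begin{equation}\label{eq_holevo}
S(\bar\rho)-\sum_ip_iS(\rho_i)=\sum_ip_iD(\rho_i\Vert\bar\rho).
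\end{equation}

The following lemma is classical. Its second part is due to Lindblad \cite{L74}, and we include a version of Ruskai's proof \cite{Ru07}.

\begin{lemma}\label{lem_relative}
\textup{(i)} If $\rho\le c\tau$, then $D(\rho\Vert\tau)\le\log c$. \quad \textup{(ii)} The map $(\rho,\tau)\mapsto D(\rho\Vert\tau)$ is convex.
\end{lemma}

\begin{proof}
(i) The logarithm is operator monotone, so $\log(\rho+c\epsilon)\le\log c+\log(\tau+\epsilon)$ for $\epsilon>0$. Take the trace against $\rho$ and let $\epsilon\to0$.

(ii) Let $(f_i)$ and $(g_j)$ be orthonormal eigenbases of $\rho$ and $\tau$, with eigenvalues $a_i$ and $b_j$, and put $c_{ij}=\sprod{g_j}{f_i}$. Since both traces equal one, Taylor's formula for $x\log x$ gives
\begin{equation*}
D(\rho\Vert\tau)=\sum_{i,j}|c_{ij}|^2\Big(a_i\log\frac{a_i}{b_j}-a_i+b_j\Big)
=\int_0^1(1-t)\sum_{i,j}\frac{|c_{ij}|^2(a_i-b_j)^2}{ta_i+(1-t)b_j}\,dt,
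\end{equation*}
where terms with $a_i=b_j=0$ are omitted. For $0<t<1$, the last sum is the maximum over all operators $Y$ of
\begin{equation*}
2\operatorname{Re}\tr\big(Y^*(\rho-\tau)\big)-t\tr(Y^*\rho Y)-(1-t)\tr(Y\tau Y^*),
\end{equation*}
as one sees by completing the square in each entry $\sprod{Yg_j}{f_i}$. It is thus a supremum of linear functions of $(\rho,\tau)$, hence convex.
\end{proof}

Since $\rho_i\le\bar\rho/p_i$, part (i) and \eqref{eq_holevo} yield
\begin{equation}\label{eq_mixture}
S\Big(\sum_ip_i\rho_i\Big)\le\sum_i\eta(p_i)+\sum_ip_iS(\rho_i).
\end{equation}

\section{Random translations on the quantized torus}\label{sec_translations}

\subsection{Quantum translations and semiclassical measures}

We use the usual quantization of $A\in\Sp_{2d}(\Z)$, see \cite{BDB,DJ} or \cite[Sec.~3]{FD}. For an integer $N\ge1$ and an admissible Bloch angle, it provides a Hilbert space $\CH_N$ of dimension $N^d$, a unitary propagator $M=M_N(A)$, and unitary operators $T(k)=T_N(k)$ for $k\in\Z^{2d}$. The operator $T(k)$ is both the quantum translation by $k/N$ and the Weyl quantization of $e_k$. We only use the relations
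\begin{equation}\label{eq_weyl}
T(k)T(l)=e^{i\pi\sigma(k,l)/N}\,T(k+l),\qquad
T(Nk)\in\Cx\,\mathrm{Id},\qquad
MT(k)M^{-1}=T(Ak),
\end{equation}
which hold for every admissible angle.

A probability measure $\mu$ on $\T^{2d}$ is a \emph{semiclassical measure} of $A$ if, along some sequence $N\to\infty$ and for some admissible angles, there are unit eigenvectors $\psi_N$ of $M_N(A)$ with
\begin{equation}\label{eq_scm}
\sprod{T_N(k)\psi_N}{\psi_N}\longrightarrow\int e_k\,d\mu\qquad\text{for all }k\in\Z^{2d}.
\end{equation}
Such a measure is $A$-invariant by \eqref{eq_weyl}. Limits in $N$ are always taken along this sequence. We write $\rho_{\psi_N}$ for the orthogonal projector on $\Cx\psi_N$. This state has zero entropy and commutes with $M$.

\subsection{Exact subadditivity at all times}

For a state $\rho$ on $\CH_N$ and a finitely supported probability measure $\nu$ on $\Z^{2d}$, define
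\begin{equation*}
\rho*\nu=\sum_k\nu(k)\,T(k)\rho\,T(k)^*.
\end{equation*}
By \eqref{eq_weyl}, this state depends only on the image of $\nu$ modulo $N$, so we may also convolve with measures on $(\Z/N\Z)^{2d}$. Moreover,
\begin{equation}\label{eq_conv}
(\rho*\nu)*\nu'=\rho*(\nu*\nu')=(\rho*\nu')*\nu,
\qquad
M(\rho*\nu)M^{-1}=(M\rho M^{-1})*A_\#\nu.
\end{equation}
The \emph{entropy gain} of $\rho$ under $\nu$ is
\begin{equation}\label{eq_gain}
\chi(\rho,\nu)=S(\rho*\nu)-S(\rho)=\sum_{k\in\operatorname{supp}\nu}\nu(k)\,D(\rho*\delta_k\Vert\rho*\nu),
\end{equation}
where the second equality is \eqref{eq_holevo}. The next lemma is what frees us from the Ehrenfest time.

\begin{lemma}\label{lem_subadd}
\textup{(i)} For all $\rho$, $\nu$ and $\nu'$, we have $\chi(\rho*\nu',\nu)\le\chi(\rho,\nu)$.

\textup{(ii)} If $\rho$ commutes with $M$, then for all $m,n\ge1$,
\begin{equation*}
\chi\big(\rho,\ \nu*A^m_\#\nu*\dots*A^{m(n-1)}_\#\nu\big)\le n\,\chi(\rho,\nu).
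\end{equation*}
\end{lemma}

\begin{proof}
(i) The gain $\chi(\rho,\nu)$ is convex in $\rho$, by \eqref{eq_gain} and Lemma \ref{lem_relative}(ii). By \eqref{eq_conv} and the unitary invariance of $S$, it takes the same value at all the states $\rho*\delta_k$. The state $\rho*\nu'$ is a convex combination of these.

(ii) Part (i) gives $\chi(\rho,\nu'*\nu'')=\chi(\rho,\nu')+\chi(\rho*\nu',\nu'')\le\chi(\rho,\nu')+\chi(\rho,\nu'')$. Conjugating by $M^{mt}$ shows that $\chi(\rho,A^{mt}_\#\nu)=\chi(\rho,\nu)$, and we conclude by induction on $n$.
\end{proof}

\subsection{Averaging over a subgroup}

For a rational subspace $W$, let $G_W$ be the image of $W\cap\Z^{2d}$ in $(\Z/N\Z)^{2d}$. This group has order $N^{\dim W}$, and we denote its uniform probability measure by $u_W$. Averaging over a large part of $G_W$ creates almost as much entropy as averaging over all of it.

\begin{lemma}\label{lem_subset}
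If $\nu$ is the uniform probability measure on a nonempty set $F\subset G_W$, then every state $\rho$ satisfies
\begin{equation*}
S(\rho*\nu)\ge S(\rho*u_W)-\log\frac{|G_W|}{|F|}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $c=|G_W|/|F|$. For $k\in G_W$ we have $\nu*\delta_k\le c\,u_W$, hence $\rho*\nu*\delta_k\le c\,\rho*u_W$. As $\nu*u_W=u_W$, formula \eqref{eq_gain} and Lemma \ref{lem_relative}(i) give $\chi(\rho*\nu,u_W)\le\log c$, which is the claim.
\end{proof}

The noncommutativity of the translations is exploited only in the following dimension count, which is the origin of the factor $1/2$.

\begin{lemma}\label{lem_heisenberg}
Let $\Gamma\subset\Z^{2d}$ be a subgroup spanning a symplectic subspace of dimension $2p$. There is $q\ge1$, independent of $N$, such that $S(\rho)\ge p\log(N/q)$ for every state $\rho$ that commutes with all the $T(k)$, $k\in\Gamma$.
\end{lemma}

\begin{proof}
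Clearing denominators in a symplectic basis of $\Gamma\otimes\Q$, we find $a_1,\dots,a_p,b_1,\dots,b_p\in\Gamma$ and $q\ge1$ with $\sigma(a_i,a_j)=0$ and $\sigma(a_i,b_j)=q\delta_{ij}$. Each eigenspace of $\rho$ is stable under the $T(k)$, $k\in\Gamma$. It therefore contains a joint eigenvector $\phi$ of the commuting operators $T(a_i)$, together with the vectors
\begin{equation*}
T(l_1b_1+\dots+l_pb_p)\phi,\qquad l_i\in\Z,\quad 0\le l_i<N/q.
\end{equation*}
By \eqref{eq_weyl}, these are again joint eigenvectors, the eigenvalue of $T(a_i)$ being multiplied by $\exp(2\pi\sqrt{-1}\,ql_i/N)$. They are thus pairwise orthogonal. Every eigenvalue of $\rho$ then has multiplicity at least $(N/q)^p$, so it is at most $(q/N)^p$.
\end{proof}

\section{Heights and saturation times}\label{sec_time}

From now on, $V$ is a rational symplectic $A$-invariant subspace.

\subsection{Splitting according to heights}

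The \emph{height} of an eigenvalue $\alpha$ of $A$ is
\begin{equation*}
s(\alpha)=\frac{1}{[\Q(\alpha):\Q]}\sum_{\beta}\log^+|\beta|,
\end{equation*}
where $\beta$ runs over the Galois conjugates of $\alpha$. Unlike Lyapunov exponents, heights always split the space over $\Q$.

\begin{lemma}\label{lem_splitting}
Let $s_1>\dots>s_r>0$ be the positive heights of the eigenvalues of $A_{|V}$, and put $s_{r+1}=0$. Then $V$ is the $\sigma$-orthogonal direct sum of rational symplectic $A$-invariant subspaces $W_1,\dots,W_{r+1}$, the last one possibly zero, such that all eigenvalues of $A_{|W_j}$ have height $s_j$. If $\dim W_j=2d_j$, then $\Lambda_+(A_{|W_j})=2d_js_j$.
\end{lemma}

\begin{proof}
Factor the characteristic polynomial of $A_{|V}$ over $\Q$. Let $f_j$ be the product, with multiplicity, of the irreducible factors whose roots have height $s_j$. The spaces $W_j=\ker f_j(A_{|V})$ are rational and invariant, their direct sum is $V$, and $\Lambda_+(A_{|W_j})=s_j\dim W_j$.

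Both $\alpha$ and $1/\alpha$ are algebraic integers, so the conjugates of $\alpha$ satisfy $\sum_\beta\log|\beta|=0$. Hence $s(1/\alpha)=s(\alpha)$. The generalized eigenspaces of a symplectic matrix for $\alpha$ and $\alpha'$ are $\sigma$-orthogonal unless $\alpha\alpha'=1$. The $W_j$ are therefore pairwise $\sigma$-orthogonal, and they are symplectic because $V$ is.
\end{proof}

\subsection{Building translations with distinct sums}

For $m\ge1$ and $R>0$, set
\begin{equation*}
\Omega_m(R)=\{a+A^mb\;:\;a,b\in V,\ |a|\le R,\ |b|\le R\}.
\end{equation*}

\begin{proposition}\label{prop_digits}
Let $W=W_j$ and $s=s_j$ with $j\le r$. There is $R\ge1$ such that, for every large enough $m$, some set $K\subset W\cap\Z^{2d}\cap\Omega_m(R)$ has the following properties.
\begin{enumerate}
\item[\textup{(i)}] $R^{-1}e^{ms\dim W}\le|K|\le e^{ms\dim W}$.
\item[\textup{(ii)}] If $N$ is large enough in terms of $m$ and $n=\big\lfloor\frac{\log N}{(m+1)s}\big\rfloor$, then the $|K|^n$ sums \eqref{eq_walk} with $k_0,\dots,k_{n-1}\in K$ are distinct modulo $N$.
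\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Let $E\subset W$ be the unstable subspace, associated with the eigenvalues of modulus greater than one, and let $\mathbb B$ be its closed unit ball. Let $\Pi:W\to E$ be the spectral projection, which commutes with $A$. Since $W\cap\Z^{2d}$ is a lattice in $W$, there is $c>0$ such that we can assign to each $y\in E$ a point $k(y)\in W\cap\Z^{2d}$ with
\begin{equation*}
|k(y)-y|\le c\qquad\text{and}\qquad|\Pi k(y)-y|\le c.
\end{equation*}
Put $L=2c+9$ and $R=L^{\dim E}$. Take $m$ so large that $\|A^{-m}_{|E}\|\le1/L$, that is, $L\mathbb B\subset A^m\mathbb B$. Let $Y$ be a maximal subset of $A^m\mathbb B$ whose points are at mutual distance at least $L$, and define $K=k(Y)$.

Clearly $K\subset\Omega_m(R)$. The points $\Pi k(y)$, $y\in Y$, lie in $2A^m\mathbb B$ and are at mutual distance at least $9$. Hence $|K|=|Y|$ and
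\begin{equation}\label{eq_digits}
|\Pi\Delta|\ge9\quad\text{and}\quad|A^{-m}\Pi\Delta|\le4\qquad\text{for every nonzero }\Delta\in K-K.
\end{equation}
The balls of $E$ of radius $L$ centered on $Y$ cover $A^m\mathbb B$, whereas the open balls of radius $L/2$ are disjoint and lie in $2A^m\mathbb B$. As $|\det A_{|E}|=e^{s\dim W}$ and $L\ge4$, comparing volumes gives (i).

\emph{The sums are distinct in $\Z^{2d}$.} The difference of the sums given by two distinct sequences is $z=\sum_{t<n}A^{mt}\Delta_t$, where the $\Delta_t\in K-K$ are not all zero. If $\ell$ is the last index with $\Delta_\ell\ne0$, then \eqref{eq_digits} gives
\begin{equation*}
|A^{-m\ell}\Pi z|\ge|\Pi\Delta_\ell|-\sum_{t<\ell}|A^{-m(\ell-t)}\Pi\Delta_t|\ge9-4\sum_{i\ge0}L^{-i}>0.
\end{equation*}
Thus $z\ne0$.

\emph{The sums are distinct modulo $N$.} For an eigenvalue $\alpha$ of $A$, let $\Pi_\alpha$ be the projector of $\Cx^{2d}$ on the kernel of $(A-\alpha)^{2d}$ along its image. Its entries lie in $\Q(\alpha)$, and the embedding that sends $\alpha$ to a conjugate $\beta$ sends $\Pi_\alpha$ to $\Pi_\beta$. Fix an integer $q\ge1$ such that the entries of all the $q\Pi_\alpha$ are algebraic integers. The Jordan form of $A$ shows that, for each eigenvalue $\beta$,
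\begin{equation*}
|\Pi_\beta z|\le C_m\,n^{2d}\,e^{mn\log^+|\beta|},
\end{equation*}
where $C_m$ does not depend on $n$ or on the $\Delta_t$.

Suppose that $z\in N\Z^{2d}$. Since $z$ is a nonzero vector of $W$, there are an eigenvalue $\alpha$ of $A_{|W}$ and a coordinate $i$ for which $q(\Pi_\alpha z)_i/N$ is a nonzero algebraic integer. Its norm from $\Q(\alpha)$ to $\Q$ is a nonzero integer, so
\begin{equation*}
1\le\prod_\beta\frac{q\,|(\Pi_\beta z)_i|}{N}\le\Big(\frac{q\,C_m\,n^{2d}\,e^{mns}}{N}\Big)^{[\Q(\alpha):\Q]},
\end{equation*}
the product being over the conjugates of $\alpha$. But $e^{mns}\le N^{m/(m+1)}$ and $n=O(\log N)$, so this is impossible for large $N$.
\end{proof}

\begin{remark}
If all eigenvalues of $A_{|W}$ have modulus $e^{\pm\lambda}$, as for the hyperbolic blocks in \cite[Thm.~1.1]{FD}, the last step needs no algebraic numbers. In that case $s=\lambda/2$, and $A^{-\lfloor mn/2\rfloor}z$ is a nonzero integer vector of length $O(n^{2d}e^{mns})=o(N)$. It is not divisible by $N$, so neither is $z$.
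\end{remark}

\section{Semiclassical estimate}\label{sec_limit}

We now bound the entropy created by a measure $\nu$ that does not depend on $N$. Identify $X=\T^{2d}/V^\sigma$ with the flat torus $V/\CL$, where the $A$-invariant lattice $\CL$ is the projection of $\Z^{2d}$ on $V$ along $V^\sigma$. The characters $e_k$ with $k\in V\cap\Z^{2d}$ descend to $X$. Fix $\delta_0>0$ such that every nonzero vector of $\CL$ is longer than $(1+\norm A)\delta_0$.

\begin{proposition}\label{prop_limit}
Let $\psi_N$ and $\mu$ be as in \eqref{eq_scm}, and let $\CP$ be a finite Borel partition of $X$ into sets of diameter at most $\delta\le\delta_0$. If $\nu$ is a probability measure with support $K\subset\Z^{2d}\cap\Omega_m(R)$, then
\begin{equation*}
\lim_{N\to\infty}S(\rho_{\psi_N}*\nu)\le H(\mu_V,\CP_m)+\log2+(4\pi R\delta)^2\log|K|.
\end{equation*}
\end{proposition}

\begin{proof}
The state $\rho_{\psi_N}*\nu$ has the same nonzero eigenvalues, with multiplicity, as the Gram matrix of the vectors $\sqrt{\nu(k)}\,T(k)\psi_N$, $k\in K$. By \eqref{eq_weyl} and \eqref{eq_scm}, the $(k,l)$ entry of this matrix tends to $\sqrt{\nu(k)\nu(l)}\int e_k\overline{e_l}\,d\mu$. Since its size is fixed, $S(\rho_{\psi_N}*\nu)$ tends to $S(\omega)$, where
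\begin{equation*}
\omega=\int_Xv(x)v(x)^*\,d\mu_V(x)
\qquad\text{and}\qquad
v(x)=\big(\sqrt{\nu(k)}\,e_k(x)\big)_{k\in K}\in\Cx^K.
\end{equation*}

We claim that the unit vector $v(x)$ varies little on each atom of $\CP_m$. Let $x$ and $y$ lie in the same atom. For $0\le t\le m$, the point $A^{-t}(x-y)$ has a lift $z_t\in V$ with $|z_t|\le\delta$. For $t<m$, the vector $Az_{t+1}-z_t$ belongs to $\CL$, so it vanishes by the choice of $\delta_0$. Hence $z_0=A^mz_m$, and for $k=a+A^mb\in K$ we get
\begin{equation*}
|\sigma(k,z_0)|=|\sigma(a,z_0)+\sigma(b,z_m)|\le2R\delta.
\end{equation*}
It follows that $1-|\sprod{v(x)}{v(y)}|^2\le|v(x)-v(y)|^2\le\epsilon$, where $\epsilon=(4\pi R\delta)^2$.

For an atom $P$ of positive measure, let $\omega_P$ be the $\mu_V$-average of $v(x)v(x)^*$ over $P$. Testing it on $v(y)$ with $y\in P$ shows that it has an eigenvalue at least $1-\epsilon$. Separating this eigenvalue from the others gives $S(\omega_P)\le\log2+\epsilon\log|K|$. It remains to apply \eqref{eq_mixture} to $\omega=\sum_P\mu_V(P)\,\omega_P$.
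\end{proof}

\section{Proof of the entropy bounds}\label{sec_proofs}

\subsection{Proof of Theorem \ref{thm_factor}}

Let $\psi_N$ and $\mu$ be as in \eqref{eq_scm}. With the notation of Lemma \ref{lem_splitting}, put
\begin{equation*}
\Lambda=\Lambda_+(A_{|V})=\sum_{j=1}^r2d_js_j.
\end{equation*}
We may assume that $r\ge1$. Fix a large $m$. For $j\le r$, let $K_j\subset W_j$ be given by Proposition \ref{prop_digits}, with a common constant $R$ independent of $m$, and let $\nu_j$ be the uniform probability measure on $K_j$. We bound from below the entropy created by $\nu=\nu_1*\dots*\nu_r$. The notation $o(1)$ refers to the limit $N\to\infty$ with $m$ fixed.

Define
\begin{equation*}
\rho_0=\rho_{\psi_N},\qquad\rho_j=\rho_{j-1}*u_{W_j}\qquad\text{and}\qquad x_j=\frac{S(\rho_j)}{\log N}\in[0,d].
\end{equation*}
By \eqref{eq_conv}, the state $\rho_j$ commutes with $M$, and with $T(k)$ whenever $k\in W_i\cap\Z^{2d}$ and $i\le j$. These vectors span the symplectic space $W_1\oplus\dots\oplus W_j$, so Lemma \ref{lem_heisenberg} gives
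\begin{equation}\label{eq_xj}
x_j\ge d_1+\dots+d_j-o(1),\qquad\text{while }x_0=0.
\end{equation}

We first treat one block. Let $n_j=\big\lfloor\frac{\log N}{(m+1)s_j}\big\rfloor$. By Proposition \ref{prop_digits}(ii), for large $N$ the image of $\nu_j*A^m_\#\nu_j*\dots*A^{m(n_j-1)}_\#\nu_j$ modulo $N$ is uniform on $|K_j|^{n_j}$ points of $G_{W_j}$. Lemmas \ref{lem_subadd}(ii) and \ref{lem_subset}, applied to $\rho_{j-1}$, then yield
\begin{equation*}
n_j\,\chi(\rho_{j-1},\nu_j)\ge S(\rho_j)-S(\rho_{j-1})-2d_j\log N+n_j\log|K_j|.
\end{equation*}
We divide by $n_j$ and use $(\log N)/n_j\to(m+1)s_j$ and $\log|K_j|\ge2md_js_j-\log R$. This gives
\begin{equation}\label{eq_block}
\chi(\rho_{j-1},\nu_j)\ge(m+1)s_j(x_j-x_{j-1})-2d_js_j-\log R-o(1).
\end{equation}

We now add up the blocks. Since $\nu_i*u_{W_i}=u_{W_i}$ modulo $N$, the state $\rho_{j-1}$ is obtained from $\rho_0*\nu_1*\dots*\nu_{j-1}$ by a further convolution. Lemma \ref{lem_subadd}(i) therefore gives
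\begin{equation}\label{eq_chain}
S(\rho_0*\nu)=\sum_{j=1}^r\chi(\rho_0*\nu_1*\dots*\nu_{j-1},\nu_j)\ge\sum_{j=1}^r\chi(\rho_{j-1},\nu_j).
\end{equation}
The heights decrease and $s_{r+1}=0$, so summation by parts and \eqref{eq_xj} show that
\begin{equation}\label{eq_abel}
\sum_{j=1}^rs_j(x_j-x_{j-1})=\sum_{j=1}^r(s_j-s_{j+1})x_j\ge\sum_{j=1}^rs_jd_j-o(1)=\frac\Lambda2-o(1).
\end{equation}
From \eqref{eq_block}, \eqref{eq_chain} and \eqref{eq_abel} we obtain
\begin{equation*}
S(\rho_{\psi_N}*\nu)\ge(m-1)\frac{\Lambda}{2}-r\log R-o(1).
\end{equation*}

On the other hand, $\nu$ does not depend on $N$ and is carried by at most $e^{m\Lambda}$ points of $\Z^{2d}\cap\Omega_m(rR)$. Let $\CP$ be a finite Borel partition of $X$ into sets of diameter at most $\delta\le\delta_0$. Letting $N\to\infty$ and applying Proposition \ref{prop_limit}, we find
\begin{equation*}
(m-1)\frac{\Lambda}{2}-r\log R\le H(\mu_V,\CP_m)+\log2+(4\pi rR\delta)^2\,m\Lambda.
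\end{equation*}
Divide by $m$ and let $m\to\infty$. By \eqref{eq_KS},
\begin{equation*}
h_{KS}(\mu_V,A)\ge\frac\Lambda2-(4\pi rR\delta)^2\Lambda,
\end{equation*}
and the theorem follows as $\delta\to0$. \qed

\subsection{Proof of Theorem \ref{thm_main} and Corollary \ref{cor_split}}

Theorem \ref{thm_main} is the case $V=\R^{2d}$ of Theorem \ref{thm_factor}.

For the corollary, put $a_i=\Lambda_+(A_{|V_i})/2$. Theorem \ref{thm_factor} applies to the symplectic subspace $\hat V_j$, so it suffices to check that $B_j\le a_1+\dots+a_j$. If $\lambda$ is a positive exponent of $A_{|V_i}$ and $i\le j$, then $\lambda\le\lambda_i$, whence
\begin{equation*}
\max\Big(\lambda-\frac{\lambda_j}{2},0\Big)\le\frac\lambda2\max\Big(2-\frac{\lambda_j}{\lambda_i},0\Big)=\frac\lambda2(1-w_{i,j}).
\end{equation*}
Summing over the exponents gives $\Lambda_0(A_{|\hat V_j})\le\sum_{i\le j}(1-w_{i,j})a_i$. Since $w_{i,j}$ is nonincreasing in $i$ and $w_{j,j}=0$, induction on $j$ yields
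\begin{equation*}
B_j\le\sum_{i\le j}(1-w_{i,j})a_i+\sum_{i<j}(w_{i,j}-w_{i+1,j})(a_1+\dots+a_i)=\sum_{i\le j}a_i,
\end{equation*}
as required. \qed

\end{document}
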